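\documentclass[reqno,11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cond}[thm]{Condition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\caF}{\mathcal{F}}
\newcommand{\caD}{\mathcal{D}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\wick}[1]{{:}#1{:}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\sgn}{sgn}

\title{Non-Gaussian fluctuations of the free energy of the Sherrington--Kirkpatrick model at low temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

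\begin{document}
\maketitle

\begin{abstract}
We study the Sherrington--Kirkpatrick model with Ising spins, Gaussian couplings and no magnetic field, at any fixed positive temperature below the critical one. Its log partition function was recently shown to have a limit law on the scale $N^{1/6}$, but that law was not identified. We prove that it has strictly positive skewness. In particular, the free energy satisfies no central limit theorem at any such temperature. The proof has two parts. A third moment inequality for convex functions of Gaussian vectors shows that vanishing skewness would force the overlap of two correlated copies of the system to concentrate. An identity obtained by rotating two rows of the coupling matrix shows that this concentration is impossible.
\end{abstract}

\section{Introduction}

The Sherrington--Kirkpatrick (SK) model assigns to $\sigma\in\{-1,1\}^N$ the energy
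\begin{equation}\label{eq:H}
H_N(\sigma)=\frac1{\sqrt N}\sum_{i<j}J_{ij}\sigma_i\sigma_j,
\end{equation}
where the $J_{ij}$ are independent standard Gaussian variables. We call
\begin{equation}
F_N=F_N(\beta)=\log\sum_{\sigma}e^{\beta H_N(\sigma)}
\end{equation}
the free energy, without dividing by $N$. The critical inverse temperature is $\beta=1$. The limit of $F_N/N$ is given by the Parisi formula \cite{Guerra,Talagrand}. We are concerned with the shape of the law of $F_N-\E F_N$.

For $\beta<1$, Aizenman, Lebowitz and Ruelle \cite{ALR} proved Gaussian fluctuations of order one. At $\beta=1$ the fluctuations are again Gaussian, with variance $\frac16\log N+O(1)$, by work of Du and Huang \cite{DH}. In a non-zero magnetic field they are Gaussian at every temperature \cite{CDP}.

The spherical version of the model behaves differently. Baik and Lee \cite{BL} showed that at low temperature its free energy follows the top eigenvalue of $J$, and so has Tracy--Widom fluctuations of order $N^{1/3}$. They pointed to the corresponding problem for Ising spins as open. For Ising spins the Tracy--Widom law has since been found when $\beta$ decreases to $1$ at a suitable rate \cite{CLSX}. For fixed $\beta>1$, replica calculations predict the scale $N^{1/6}$ and a non-Gaussian law \cite{PR09,PR10}, and simulations of the ground state energy show a skewed distribution \cite{Boettcher}.

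The scale is now known. After Chatterjee's bound $\Var F_N=O(N/\log N)$ \cite{Chatterjee}, Aronow and Lopatto \cite{AL1} placed the variance between constant multiples of $N^{4/15}$ and $N^{7/15}$. The exponent $1/3$ was obtained in \cite{OAI1}, and the following theorem in \cite{OAI2}.

\begin{thm}[\cite{OAI2}]\label{thm:known}
Fix $\beta>1$. Let $F$ be the sum of $F_N$ and an independent centered Gaussian variable of variance $\beta^2/2$. For every integer $k\ge1$ there are $a_k(\beta)\in\R$ and $c_k>0$ such that
\begin{equation}\label{eq:rate}
N^{-k/6}\,\E(F-\E F)^k=a_k(\beta)+O(N^{-c_k}),
\end{equation}
and $a_2(\beta)>0$. The variable $(F_N-\E F_N)/\sqrt{\Var F_N}$ converges in distribution to a law $\nu_\beta$ whose $k$-th moment is $a_k/a_2^{k/2}$.
\end{thm}

This theorem does not say whether $\nu_\beta$ is Gaussian. The known tail estimates do not settle the question either. The upper tail exponent $6/5$ is proved in \cite{AL1} for deviations of order at least $N^{1/3}$, and its constant is found in \cite{Pei} for deviations of order $N$. Such deviations are invisible in the limit law. Our main result answers the question.

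\begin{thm}\label{thm:main}
For every $\beta>1$,
\begin{equation}
\lim_{N\to\infty}N^{-1/2}\,\E(F_N-\E F_N)^3=a_3(\beta)>0 .
\end{equation}
Hence $\nu_\beta$ has strictly positive skewness and is not Gaussian. No centering and scaling of $F_N$ converges to a non-degenerate Gaussian law along any subsequence.
\end{thm}

The asymmetry also appears in the median and in both tails.

\begin{cor}\label{cor:shape}
For every $\beta>1$, the law $\nu_\beta$, which has mean $0$ and variance $1$, has a strictly negative median. There is $\delta>0$ such that, for all large $x$,
\begin{equation}
\nu_\beta((x,\infty))\ge e^{-(1-\delta)x^2/2},\qquad
\nu_\beta((-\infty,-x))\le e^{-(1+\delta)x^2/2}.
\end{equation}
\end{cor}

Thus the change from Gaussian to non-Gaussian fluctuations that Baik and Lee found on the sphere also takes place on the hypercube. We do not identify $\nu_\beta$. In particular, we do not prove the expected statement that it differs from the standardized Tracy--Widom law, whose skewness is positive too. We also do not treat $\beta=\infty$.

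\medskip

No contour integral formula is available for Ising spins. We use instead a representation of the third moment, which holds for convex functions in general.

\begin{lem}\label{lem:third}
Let $F:\R^d\to\R$ be smooth and convex, with bounded derivatives of every positive order. Let $(g_t)_{0\le t\le1}$ be a standard Brownian motion in $\R^d$ with filtration $(\caF_t)$, and put
\[
D_t=\E[\nabla F(g_1)\mid\caF_t],\qquad K_t=\E[\nabla^2F(g_1)\mid\caF_t],\qquad V=\int_0^1D_r\,\dd r .
\]
Then $\kappa:=\E(F(g_1)-\E F(g_1))^3$ satisfies, for every $0\le t<1$,
\begin{equation}\label{eq:third}
\kappa=3\,\E[V\cdot K_1V]\ \ge\ \frac{(1-t)^3}{4}\,\E\Tr K_t^3 .
\end{equation}
\end{lem}

The sign $\kappa\ge0$ is known. It follows from Ehrhard's inequality \cite{Ehrhard}, or from Chen's convexity theorem \cite{Chen23}. The equality in \eqref{eq:third} is a second variation of the stochastic control formula for Gaussian exponential moments, in the spirit of \cite{AC2}. What we need is the lower bound.

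The proof of Theorem~\ref{thm:main} is by contradiction. If $a_3=0$, then by \eqref{eq:rate} the skewness is smaller than a negative power of $N$, so that factors $N^{o(1)}$ are harmless. We reveal the couplings as a Brownian motion and select a time $t$ at which the variance is being produced. Using Lemma~\ref{lem:third}, we show that two copies of the system that share the couplings up to time $t$ have overlap close to $\pm S$, for a deterministic $S=S_N\to0$. The same holds at an earlier time $t'$, with a smaller value $S'$. We then compute one trace in two ways. Gaussian integration by parts gives a positive multiple of $t-t'$. A cavity expansion gives a negative multiple of $S^2$ when $S'/S$ is small. The lower order terms of that expansion vanish exactly, because the quadratic part of the free energy in two rows of $J$ is invariant under rotations that mix the rows. This last step is a small-overlap analogue of the convexity argument used to prove disorder chaos \cite{Chen13}. The use of correlated copies to study the variance goes back to \cite{Chatterjee}.

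Besides Theorem~\ref{thm:known}, we use the convergence of the overlap array proved by Aronow and Lopatto \cite{AL2}, and two properties of the Parisi solution from \cite{Lopatto,Pei}. These sources are recent preprints. Sections~\ref{sec:general} and~\ref{sec:verify} state exactly what is taken from them.

\medskip

Section~\ref{sec:general} lists the conditions that we need and states a finite-$N$ result under them. Section~\ref{sec:verify} checks the conditions and deduces Theorem~\ref{thm:main} and Corollary~\ref{cor:shape}. Lemma~\ref{lem:third} is proved in Section~\ref{sec:third}. The concentration of the overlap is derived in Section~\ref{sec:conc}. The two evaluations of the trace occupy Sections~\ref{sec:ibp} and~\ref{sec:cavity}. One constant is identified in the Appendix.

\begin{rem}[Notation]
The Euclidean inner product and norm of vectors, matrices and tensors are written $X\cdot Y$ and $|X|$. The operator norm is $\|X\|_\op$, and $\|X\|_p=(\E|X|^p)^{1/p}$. The letters $C,c$ stand for positive constants that do not depend on $N$ and may change between lines. Inequalities are asserted for large $N$.
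\end{rem}

\begin{defn}[Orders of magnitude]
Let $X=X_N$ be random tensors and $A=A_N>0$ numbers. We write $X\prec A$, $X=O_*(A)$, or $X=o_*(A)$ if, for every fixed $p<\infty$, the ratio $\|X\|_p/A$ is at most $N^{o(1)}$, is bounded, or tends to zero, respectively. We write $X\ll A$ if $X\prec A$ and $\|X\|_1\le N^{-c}A$ for some $c>0$.
\end{defn}

By H\"older's inequality, $X\ll A$ implies $\|X\|_p\le N^{-c_p}A$ for every $p$. Hence $X\ll A$ implies $X=o_*(A)$ and $|X|^\gamma\ll A^\gamma$ for $\gamma>0$. If also $Y\prec B$, then $|X||Y|\ll AB$. All four relations are preserved by conditional expectation.

\section{General results}\label{sec:general}

\subsection{Definitions and conditions}

Fix $\beta>1$. Let $g$ be a standard Gaussian vector in the Euclidean space of symmetric $N\times N$ matrices, and put
\begin{equation}
J=\sqrt2\,g,\qquad y=\frac{\sigma}{\sqrt N},\qquad\psi=yy^T,\qquad b=\beta\sqrt{N/2},\qquad F(g)=\log\sum_\sigma e^{b\,g\cdot\psi}.
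\end{equation}
The variables $J_{ij}$, $i<j$, and $g_{ii}$ are orthonormal coordinates of $g$, and $b\,g\cdot\psi=\beta H_N(\sigma)+b\Tr g/N$. So $F=F(g)$ is the variable in Theorem~\ref{thm:known}. It has the same third central moment as $F_N$, which we denote by $\kappa$.

We write $\langle\cdot\rangle$ for the Gibbs average, $\sigma^1,\sigma^2,\dots$ for replicas, and $R_{aa'}=y^a\cdot y^{a'}$ for their overlaps. The Gibbs measure does not depend on the diagonal of $g$. The model is invariant under permutations of the sites. It is also invariant under the \emph{gauge flip} at a site $i$, which changes the signs of $\sigma_i$ and of all $J_{ik}$, $k\ne i$.

Let $\zeta$ be the Parisi measure, and let $\Phi$ solve the Parisi equation
\[
\partial_q\Phi+\frac{\beta^2}2\left(\partial_h^2\Phi+\zeta([0,q])(\partial_h\Phi)^2\right)=0,\qquad\Phi(1,h)=\log\cosh h .
\]
Set $\omega=N^{1/6}$. We use three conditions.

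\begin{cond}[Scale of the fluctuations]\label{cond:scale}
$F-\E F\prec\omega$ and $\Var F\ge N^{-o(1)}\omega^2$.
\end{cond}

\begin{cond}[Overlap array]\label{cond:array}
Under $\E\langle\cdot\rangle$, the finite-dimensional distributions of $(|R_{aa'}|)_{a<a'}$ converge to those of the overlap array of the Ruelle probability cascade with overlap law $\zeta$.
\end{cond}

\begin{cond}[Parisi solution at the origin]\label{cond:parisi}
We have $0\in\supp\zeta$, and
\[
\int q\,\dd\zeta(q)=1-\frac1\beta,\qquad\vartheta_*:=\partial_h^4\Phi(0,0)\ne0 .
\]
\end{cond}

\subsection{Result for the third moment}

\begin{thm}\label{thm:general}
Under Conditions~\ref{cond:scale}, \ref{cond:array} and~\ref{cond:parisi}, we have $\kappa\ge N^{1/2-o(1)}$.
\end{thm}

This statement uses neither the existence of a limit law nor the rate in \eqref{eq:rate}. Its proof occupies Sections~\ref{sec:third}--\ref{sec:cavity} and the Appendix.

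\section{Verification of the conditions and consequences}\label{sec:verify}

The three conditions hold for every $\beta>1$.

\begin{enumerate}
\item Condition~\ref{cond:scale} follows from \eqref{eq:rate} with $k$ even.

\item Condition~\ref{cond:array} is the zero-field SK case of the main result of \cite{AL2}.

\item In Condition~\ref{cond:parisi}, the fact that $0\in\supp\zeta$ is from \cite{AC1}. The statements $\partial_h^2\Phi(0,0)=1/\beta$ and $\vartheta_*\ne0$ are contained in \cite[Theorems~1 and~2]{Pei}. They rest on Lopatto's description of $\supp\zeta$, and the first is also proved in \cite{Lopatto}.

To obtain the mean of $\zeta$, let $X_q$ be the diffusion associated with the Parisi equation and let $\Gamma(q)=\E[\partial_h\Phi(q,X_q)^2]$. By It\^o's formula, $\dd\,\E\partial_h^2\Phi(q,X_q)=-\zeta([0,q])\,\dd\Gamma(q)$. Also $\E\partial_h^2\Phi(1,X_1)=1-\Gamma(1)$, and $\Gamma(q)=q$ on $\supp\zeta$ by \cite{AC1}. Therefore $\partial_h^2\Phi(0,0)=1-\int q\,\dd\zeta$.
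\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $a_3\le0$, then \eqref{eq:rate} gives $\kappa\le CN^{1/2-c_3}$, contrary to Theorem~\ref{thm:general}. So $a_3>0$. The last assertion follows from Theorem~\ref{thm:known} and the convergence of types theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:shape}]
Let $G$ be a standard Gaussian variable. Since $F_N$ is convex in $J$, Ehrhard's inequality \cite{Ehrhard} shows that the nondecreasing map carrying the law of $G$ to that of $F_N$ is convex. Convergence of quantiles then shows that $\nu_\beta$ is the law of $\Psi(G)$, with $\Psi$ convex and nondecreasing. By Theorem~\ref{thm:main}, $\Psi$ is not affine. Hence the median satisfies $\Psi(0)<\E\Psi(G)=0$. Gaussian integration by parts and the Poincar\'e inequality give
\[
\Psi'(-\infty)<\E\Psi'(G)=\E[G\Psi(G)]\le1\le\|\Psi'(G)\|_2<\Psi'(+\infty).
\]
The two tail bounds follow from $\Psi'(-\infty)<1<\Psi'(+\infty)$.
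\end{proof}

\section{Integral representation of the third moment}\label{sec:third}

In this section $F$ is as in Lemma~\ref{lem:third}. Put $f(t,x)=\E F(x+g_{1-t})$ and $M_t=f(t,g_t)$. Then $D_t$ and $K_t$ are the gradient and the Hessian of $f(t,\cdot)$ at $g_t$, and
\[
\dd M_t=D_t\cdot\dd g_t,\qquad\dd D_t=K_t\,\dd g_t .
\]
The matrix $K_t$ is a positive semidefinite martingale. Throughout the paper, $s=1-t$.

\begin{proof}[Proof of Lemma~\ref{lem:third}]
The Clark--Ocone formula gives
\begin{equation}\label{eq:clark}
|D_t|^2=\E|D_t|^2+2\int_0^t\E[K_tD_t\mid\caF_r]\cdot\dd g_r .
\end{equation}
By It\^o's formula and \eqref{eq:clark},
\[
\kappa=3\int_0^1\E[(M_t-M_0)|D_t|^2]\,\dd t=6\int_0^1\!\!\int_0^t\E[D_r\cdot K_tD_t]\,\dd r\,\dd t .
\]
We may replace $K_t$ by $K_1$ in the last expression. This gives the equality in \eqref{eq:third}.

For the inequality, let $\varphi(r)=\sqrt3\,s^{-3/2}(r-t)(1-r)$ on $[t,1]$, and $\varphi=0$ on $[0,t]$. Then $\int(\varphi')^2=1$ and $(\int\varphi)^2=s^3/12$. The standard Gaussian vector $\xi=\int\varphi'(r)\,\dd g_r$ has covariance $\varphi(r)I$ with $g_r$. In particular it is independent of $(g_t,g_1)$. Put $U=K_t\xi$. Then
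\[
\E[U\cdot K_1U]=\E\Tr(K_tK_1K_t)=\E\Tr K_t^3 .
\]
Integration by parts in $\xi$ gives
\[
\E[U\cdot K_1V]=\int_t^1\varphi(r)\,\E\Tr(K_tK_1K_r)\,\dd r=\int_t^1\varphi(r)\,\E\Tr(K_tK_r^2)\,\dd r\ge\Big(\int\varphi\Big)\E\Tr K_t^3,
\]
because $\E[K_r^2\mid\caF_t]-K_t^2$ is positive semidefinite. The Cauchy--Schwarz inequality for the form $\E[U\cdot K_1V]$ now yields $\frac{s^3}{12}\E\Tr K_t^3\le\kappa/3$.
\end{proof}

\begin{cor}\label{cor:bounds}
For $0\le t<1$,
\begin{gather}
s|D_t|^2+\tfrac12s^2|K_t|^2\le\Var(F(g_1)\mid\caF_t),\qquad\big\|\,\|K_t\|_\op\big\|_3\le\frac{(4\kappa)^{1/3}}s,\label{eq:DK}\\
\Var|D_t|^2\le4(4\kappa)^{2/3}\,\frac{\log(1/s)}s\,\|D_t\|_6^2 .\label{eq:varD}
\end{gather}
\end{cor}

\begin{proof}
The first bound is Bessel's inequality for the Hermite components of degrees one and two in $g_1-g_t$. The second follows from \eqref{eq:third}. Next, let $r\le t$ and let $a$ be an $\caF_r$-measurable unit vector. Positivity of $K_t$ gives
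\[
\E[a\cdot K_tD_t\mid\caF_r]^2\le(a\cdot K_ra)\,\E[D_t\cdot K_tD_t\mid\caF_r].
\]
So \eqref{eq:clark} implies $\Var|D_t|^2\le4\int_0^t\E[\|K_r\|_\op\|K_t\|_\op|D_t|^2]\,\dd r$. Apply H\"older's inequality and \eqref{eq:DK}.
\end{proof}

\section{Concentration of the overlap}\label{sec:conc}

We return to the SK model and assume the three conditions. Suppose that Theorem~\ref{thm:general} fails. Then along a subsequence
\begin{equation}\label{eq:contra}
\kappa\le N^{-c}\omega^3 .
\end{equation}
\emph{This assumption is in force for the rest of the paper.} We pass to further subsequences when convenient.

Let $g_t$ be a Brownian motion in the symmetric matrices. Given its path, sample $\sigma$ from the Gibbs measure of $g_1$. Define
\begin{equation}
\rho_t=\E[\psi\mid\caF_t]=\frac{D_t}b,\qquad u(t)=\E|\rho_t|^2,\qquad v(t)=\E(F-M_t)^2=b^2\int_t^1u(r)\,\dd r .
\end{equation}
The function $u$ is continuous, nondecreasing and at most $1$. Gauge invariance gives $\rho_0=I/N$, so $u(0)=1/N$. By \eqref{eq:DK}, for any sequence of times $t<1$,
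\begin{equation}\label{eq:orders}
D_t\prec\omega/\sqrt s,\qquad K_t\prec\omega/s,\qquad\|K_t\|_\op\ll\omega/s .
\end{equation}

\subsection{Choice of two times}

\begin{defn}
A sequence of times $t=1-s$ is \emph{admissible} if
\begin{enumerate}[(a)]
\item $b^2s\,u(t)=N^{o(1)}\omega^2$, and
\item for every $\gamma>0$ there is $c>0$ such that $v(1-sN^{-\gamma})\le N^{-c}\omega^2$.
\end{enumerate}
\end{defn}

For an admissible time we write $S=\sqrt{u(t)}$. Property (a) says that
\begin{equation}\label{eq:sS}
sS^2=N^{-2/3+o(1)}.
\end{equation}
In particular $s\ge N^{-2/3-o(1)}$ and $S\ge N^{-1/3-o(1)}$. Fix the constant
\begin{equation}\label{eq:eta}
\eta=\min\Big\{\frac12,\ \frac13e^{-\beta^2/2}|\vartheta_*|\Big\}.
\end{equation}

\begin{lem}\label{lem:times}
Along a subsequence there are admissible times $t'<t$ such that
\[
u(t')=\eta^2u(t),\qquad1-t'\le N^{o(1)}s,\qquad t-t'\ge N^{-o(1)}s .
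\]
\end{lem}

\begin{proof}
For $a\ge0$ let $d_N(a)=\log\big(v(0)/v(1-N^{-a})\big)/\log N$. This function vanishes at $0$ and is nondecreasing. It is $1$-Lipschitz, since $v(1-s)/s$ is nonincreasing in $s$. Along a subsequence it converges locally uniformly to a function $d$. The bound $v(1-s)\le b^2s$ gives $d(a)\ge a-2/3$. Let $a_0\le2/3$ be the largest zero of $d$.

We have $v(1-N^{-a_0})=N^{o(1)}\omega^2$ and $v(1-N^{-1})=O(1)$. Their difference is the integral of $b^2s\,u(1-s)$ against $\dd s/s$ over $[N^{-1},N^{-a_0}]$. So some $s$ in this interval satisfies
\[
N^{-o(1)}\omega^2\le b^2s\,u(1-s)\le v(1-s)\le v(0).
\]
This gives (a) for $t=1-s$. It also forces $s=N^{-a_0+o(1)}$, and (b) follows from $d(a_0+\gamma)>0$.

Since $u(0)=1/N=o(u(t))$, there is $t'<t$ with $u(t')=\eta^2u(t)$. Then $1-t'\le v(0)/(b^2u(t'))=N^{o(1)}s$, so $t'$ is admissible too. Finally, by \eqref{eq:DK},
\[
(1-\eta^2)b^2u(t)=\int_{t'}^t\E|K_r|^2\,\dd r\le\frac{2(t-t')v(0)}{s^2},
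\]
which gives the last claim.
\end{proof}

\subsection{The conditional fourth moment tensor}

Let $Q_t=\E[\psi\otimes\psi\mid\caF_t]=\E[y^{\otimes4}\mid\caF_t]$ and $C_t=Q_t-\rho_t\otimes\rho_t$. We regard both as positive semidefinite operators on symmetric matrices.

\begin{lem}\label{lem:C}
If $t$ is admissible, then $|\rho_t|^2-S^2\ll S^2$ and $C_t\ll S^2$.
\end{lem}

\begin{proof}
The first claim follows from \eqref{eq:varD}, \eqref{eq:contra} and \eqref{eq:orders}. For the second, we shift the couplings by a random matrix. We need two observations.

First, for any symmetric matrix $a$ and any real number $\lambda$,
\begin{equation}\label{eq:gibbs}
\big\langle(b\,a\cdot\psi-\lambda)^2\big\rangle^{1/2}\le2+\max_\pm\big(F(g_1\pm a)-F(g_1)\mp\lambda\big).
\end{equation}
Indeed $|X|\le\log(2e\cosh X)$ for real $X$, and $\log^2$ is concave on $[e,\infty)$. Jensen's inequality gives \eqref{eq:gibbs}.

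Second, let $\Sigma$ be $\caF_t$-measurable and positive semidefinite, with $|\Sigma|\le1$. Given $\caF_t$, let $a$ be centered Gaussian with covariance $s\Sigma/4$, independent of the future path and of $\sigma$. Let $t+s/2\le t_2\le1$ and $|\tau|\le1$. Given $\caF_t$, the law of $(g_{t_2}+\tau a,g_1+\tau a)$ has a density $\Lambda$ with respect to that of $(g_{t_2},g_1)$, and
\begin{equation}\label{eq:density}
\E[\Lambda^2\mid\caF_t]=\prod_i(1-\lambda_i^2)^{-1/2}\le1+\tau^4 .
\end{equation}
Here the $\lambda_i$ are the eigenvalues of $\tau^2s\Sigma/(4(t_2-t))$, so that $\sum\lambda_i^2\le\tau^4/4$. Consequently the $L^p$ norm of a function of the shifted pair is at most twice the $L^{2p}$ norm of the same function of the unshifted pair. This holds conditionally on $\caF_t$ as well.

Take first $\Sigma=Q_t/|Q_t|$, $t_2=1$ and $\lambda=0$. Squaring \eqref{eq:gibbs} and averaging gives
\[
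\tfrac14b^2s\,|Q_t|\le C+C\,\E[(F-\E F)^4\mid\caF_t]^{1/2}.
\]
Hence $Q_t\prec S^2$, and so $C_t\prec S^2$. It remains to prove $\E|C_t|\le N^{-c}S^2$.

Let $t_2=1-sN^{-\gamma}$. The law of total covariance gives $C_t=C'+C''$, where
\[
C'=\E[C_{t_2}\mid\caF_t],\qquad C''=b^{-2}\int_t^{t_2}\E[K_r^2\mid\caF_t]\,\dd r .
\]
Since $|K_r^2|\le\|K_r\|_\op|K_r|$, the bounds \eqref{eq:DK} give $\E|C''|\le N^{\gamma+o(1)}\kappa^{1/3}\omega/(b^2s)$. By \eqref{eq:contra} this is at most $N^{-c}S^2$ if $\gamma$ is small enough. Fix such a $\gamma$.

To bound $C'$, take $\Sigma=C'/|C'|$, with $\Sigma=0$ if $C'=0$. Put
\[
\Delta(\tau)=F(g_1+\tau a)-f(t_2,g_{t_2}+\tau a),\qquad B(\tau)=f(t_2,g_{t_2}+\tau a)-M_{t_2}-\tau\,a\cdot D_{t_2}.
\]
Apply \eqref{eq:gibbs} with $\tau a$ in place of $a$ and $\lambda=\tau\,a\cdot D_{t_2}$, where $0<\tau\le1$. The quantities in the maximum are $\Delta(\pm\tau)-\Delta(0)+B(\pm\tau)$. Since $a$ is symmetric in law,
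\begin{equation}\label{eq:Cprime}
\tfrac14b^2s\tau^2\,\E|C'|\le C\big(1+\|\Delta(0)\|_4^2+\|B(\tau)\|_2^2\big).
\end{equation}
By admissibility, $\Delta(0)\ll\omega$. So $\|\Delta(0)\|_4\le N^{-c_0}\omega$ for some $0<c_0<1/6$.

The function $B$ is convex and nonnegative, and $B(0)=0$. Thus $B(\tau)\le\tau(B(1)+B(-1))$. The linear terms cancel in this sum, so $\|B(\tau)\|_4\le N^{o(1)}\tau\omega$. On the other hand, \eqref{eq:density} gives
\[
\E B(\tau)=\E[(\Lambda-1)(M_{t_2}-\E F)]\le N^{o(1)}\tau^2\omega .
\]
Therefore $\|B(\tau)\|_2^2\le\|B(\tau)\|_1^{2/3}\|B(\tau)\|_4^{4/3}\le N^{o(1)}\tau^{8/3}\omega^2$. Choosing $\tau=N^{-c_0/2}$ in \eqref{eq:Cprime} gives $\E|C'|\le N^{-c}S^2$.
\end{proof}

Let $y,y'$ come from two copies of the system that are conditionally independent given $\caF_t$, and let $R=y\cdot y'$. By Lemma~\ref{lem:C},
\begin{equation}\label{eq:R2}
\E[(R^2-S^2)^2\mid\caF_t]=|Q_t|^2-2S^2|\rho_t|^2+S^4\ll S^4 .
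\end{equation}

\subsection{Factorization of replica tensors}

From now on $t'$ and $t$ are the times of Lemma~\ref{lem:times}, and $S=\sqrt{u(t)}$. Let $g^\circ$ be the submatrix of $g_t$ with both indices at least $3$.

\begin{lem}\label{lem:rankone}
There is a vector $\mu=\mu(g^\circ)\in\R^N$, with $\mu_1=\mu_2=0$, such that
\[
\rho_t-\mu\mu^T\ll S,\qquad|\mu|^2-S\ll S .
\]
\end{lem}

\begin{proof}
Write $\rho=\rho_t$. The tensor $Q_t$ is symmetric in its four indices, so
\[
2(\Tr\rho^2)^2-2\Tr\rho^4=\sum_{i,j,k,l}(\rho_{ij}\rho_{kl}-\rho_{ik}\rho_{jl})^2\le4|C_t|^2\ll S^4 .
\]
Let $m$ be a top eigenvector of $\rho$, normalized so that $|m|^2$ is the top eigenvalue. Since $\Tr\rho^4\le|m|^4\Tr\rho^2$, the left side is at least $2(\Tr\rho^2-|m|^4)^2=2|\rho-mm^T|^4$. So $\rho-mm^T\ll S$.

Let $\rho^\circ=\E[\rho\mid g^\circ]$. At most a fraction $4/N$ of the pairs $i<j$ meet $\{1,2\}$. The Poincar\'e inequality and the symmetry of the sites give
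\[
\E|\rho-\rho^\circ|^2\le\frac{4\,\E|K_t|^2}{Nb^2}\le N^{o(1)}\frac{S^2}{Ns}.
\]
Since $Ns\ge N^{1/3-o(1)}$, we get $\rho-\rho^\circ\ll S$. The gauge flips at sites $1$ and $2$ show that $\rho^\circ$ is block diagonal, with first block $I_2/N$. Let $\mu\mu^T$ be a best rank one approximation of the second block. Then $|\rho^\circ-\mu\mu^T|\le2/N+|\rho^\circ-mm^T|\ll S$. This proves the first claim, and the second follows from Lemma~\ref{lem:C}.
\end{proof}

We use $\mu$ to fix the global sign of a configuration. Put
\begin{equation}
\epsilon=\epsilon(\sigma)=\sgn(\mu\cdot y),\qquad x=\epsilon y,
\end{equation}
with $\sgn0=1$. The sign $\epsilon$ does not depend on $\sigma_1$, $\sigma_2$, or the first two rows of the couplings.

\begin{lem}\label{lem:factor}
We have $S\to0$ and $\E(\mu\cdot x-S)^2=o(S^2)$. Moreover, fix $n$, $\ell\ge1$ and indices $a_1,\dots,a_\ell\le n$, not necessarily distinct. Let $w$ be a function of $\sigma^1,\dots,\sigma^n$ with $|w|\le C$, and put
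\[
T=\E\big[\langle w\,y^{a_1}\otimes\dots\otimes y^{a_\ell}\rangle\mid\caF_t\big],\qquad\bar w=\E\big[\langle w\,\epsilon^{a_1}\cdots\epsilon^{a_\ell}\rangle\mid\caF_t\big].
\]
\begin{enumerate}[(i)]
\item If $\ell\le4$, then $T-\bar w\mu^{\otimes\ell}\ll S^{\ell/2}$. In particular $T=O_*(S^{\ell/2})$.
\item If $\ell\ge5$, then $T=o_*(S^2)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $y,y',R$ be as in \eqref{eq:R2}. We first show that
\begin{equation}\label{eq:lift}
\E[(x\cdot x'-S)^4\mid\caF_t]\ll S^4 .
\end{equation}
Put $R_0=(\mu\cdot y)(\mu\cdot y')/S$. By Lemma~\ref{lem:rankone},
\[
\E[(R-R_0)^2\mid\caF_t]=|\rho_t|^2-\frac{2|\rho_t\mu|^2}S+\frac{(\mu\cdot\rho_t\mu)^2}{S^2}\ll S^2 .
\]
If $x\cdot x'<-S/2$, then $RR_0\le0$ and so $|R-R_0|>S/2$. This event therefore has conditional probability $\ll1$. Since $|x\cdot x'|=|R|$,
\[
(x\cdot x'-S)^4\le C(R^2-S^2)^2+CS^4\,\mathbf 1\{x\cdot x'<-S/2\}.
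\]
Together with \eqref{eq:R2}, this proves \eqref{eq:lift}.

Let $\bar\mu=\E[x\mid\caF_t]$ and $\tilde x=x-\bar\mu$. The variable $\tilde x\cdot\tilde x'$ is obtained from $x\cdot x'-S$ by centering in each argument. So \eqref{eq:lift} gives
\[
|\bar\mu|^2-S\ll S,\qquad\E[(\tilde x\cdot\tilde x')^4\mid\caF_t]\ll S^4 .
\]
Let $\ell\le4$, substitute $y^a=\epsilon^a(\bar\mu+\tilde x^a)$ in $T$, and expand. We compute the squared norm of each term using two conditionally independent copies of the system. By H\"older's inequality, a term with $k\ge1$ factors $\tilde x$ has squared norm at most
\[
C|\bar\mu|^{2(\ell-k)}\,\E[|\tilde x\cdot\tilde x'|^k\mid\caF_t]\ll S^\ell .
\]
This proves (i) with $\bar\mu$ in place of $\mu$. In particular $\rho_t-\bar\mu\bar\mu^T\ll S$. As $\mu\cdot\bar\mu\ge0$, we have $|\mu-\bar\mu|^4\le2|\mu\mu^T-\bar\mu\bar\mu^T|^2\ll S^2$, and (i) follows. The first two conditional moments of $\mu\cdot x$ are $\mu\cdot\bar\mu$ and $\mu\cdot\rho_t\mu$. Hence $\E(\mu\cdot x-S)^2=o(S^2)$.

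Next take $k$ replicas from the Gibbs measure. With probability tending to one, $|\mu|^2\le2S$ and $\mu\cdot x^a\ge S/2$ for all $a\le k$. Then $|\sum_ax^a|^2\ge k^2S/8$. On the other hand, $0\in\supp\zeta$, so in the Ruelle cascade $k$ replicas have all their mutual overlaps below $1/k$ with positive probability. By Condition~\ref{cond:array}, the event $|\sum_ax^a|^2\le2k$ has probability bounded away from zero. So $\limsup S\le16/k$ for every $k$, and $S\to0$.

Finally let $\ell\ge5$. Using two copies again, and $|R|\le1$,
\[
|T|^2\le C\,\E[|R|^5\mid\caF_t]\le CS^5+C\,\E[(x\cdot x'-S)^4\mid\caF_t]=o_*(S^4).\qedhere
\]
\end{proof}

\section{Evaluation by integration by parts}\label{sec:ibp}

Run the Brownian motion up to time $t'$, and then along two conditionally independent branches $A$ and $B$ up to time $t$. A superscript $A$ or $B$ denotes an object at time $t$ on that branch. For example, $J^A=\sqrt2\,g_t^A$. The trace that we compute in two ways is
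\begin{equation}\label{eq:Theta}
\Theta=\frac1{\sqrt N}\,\E\Tr\Big((\rho^AJ^A-J^A\rho^A)\,\rho^A(\rho^B)^2\Big).
\end{equation}
The variable $\rho^A\cdot\rho^B$ is a conditional expectation of the squared overlap of two copies that split at $t'$. So \eqref{eq:R2} at the admissible time $t'$, together with Lemma~\ref{lem:rankone}, gives
\begin{equation}\label{eq:cross}
(\mu^A\cdot\mu^B)^2-\eta^2S^2\ll S^2 .
\end{equation}

\begin{prop}\label{prop:ibp}
$\Theta\ge(1-o(1))\,\eta^2(t-t')S^4-N^{-c}S^5/\omega$.
\end{prop}

\begin{proof}
Write $X=\rho^A$ and $Y=\rho^B$. Then
\[
\sqrt N\,\Theta=\sum_{i,j}\E\big[J^A_{ij}\,(XYYX-XXYY)_{ji}\big].
\]
Let $P=K_t/b^2$, so that $P_{ij,kl}=\E[\langle y_iy_jy_ky_l\rangle-\langle y_iy_j\rangle\langle y_ky_l\rangle\mid\caF_t]$. We integrate by parts in $J^A_{ij}$. This replaces one factor $X_{kl}$ by $t\beta\sqrt NP^A_{ij,kl}$, or one factor $Y_{kl}$ by $t'\beta\sqrt NP^B_{ij,kl}$.

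If the first or the last letter of a word is differentiated, it is replaced by the symmetric matrix $T_{ik}=\sum_jP_{ij,jk}$ of its branch. These terms contribute to $\Theta/\beta$ the amount
\[
2t\,\E\Tr(T^AXY^2)-t\,\E\Tr(T^AXY^2)-t'\,\E\Tr(X^2YT^B)=(t-t')\,\E\Tr(T^AXY^2).
\]
Here we used transposition and the exchangeability of the branches. By Lemma~\ref{lem:factor},
\[
T=\E\big[\langle y^1\otimes y^1-R_{12}\,y^1\otimes y^2\rangle\mid\caF_t\big]=\theta\mu\mu^T+o_*(S),\qquad\theta=1-\E[\langle x^1\cdot x^2\rangle\mid\caF_t].
\]
Conditions~\ref{cond:array} and~\ref{cond:parisi} give $\E\theta\ge1-\E\langle|R_{12}|\rangle=1/\beta+o(1)$. By \eqref{eq:cross},
\[
\beta\,\E\Tr(T^AXY^2)=\beta\,\E\big[\theta^A|\mu^A|^2|\mu^B|^2(\mu^A\cdot\mu^B)^2\big]+o(S^4)\ge(1-o(1))\eta^2S^4 .
\]

If an inner letter is differentiated, we get a bounded multiple of $\E\sum P_{ij,kl}L_{jk}L'_{li}$. Here $L$ and $L'$ are products of the matrices $X$ and $Y$, with three factors in all. Replace each factor by its approximation $\mu\mu^T$. By the Cauchy--Schwarz inequality, the error is at most $|P|$ times a quantity that is $\ll S^3$. After the replacement $L$ and $L'$ have rank at most one, so the sum is at most $\|P\|_\op|L||L'|$ in absolute value. By \eqref{eq:orders}, both contributions are $\ll S^3\omega/(b^2s)=N^{o(1)}S^5/\omega$.
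\end{proof}

\section{Evaluation by the cavity method}\label{sec:cavity}

\subsection{Dependence on two rows}

Consider one branch, with $J=\sqrt2\,g_t$. For $i=1,2$ let $\xi_i=(J_{ik})_{k\ge3}$, and let $\nabla_i$ be the gradient in $\xi_i$. In this section $\nabla=(\nabla_1,\nabla_2)$, and $\partial$ is the derivative in $J_{12}$. Vectors indexed by $k\ge3$ are extended by zero. We write $f=f(t,g_t)$, $\E^\circ=\E[\,\cdot\mid g^\circ]$, and
\[
\alpha_i=\E[\sigma_iy\mid\caF_t].
\]
Thus $\alpha_i$ is $\sqrt N$ times the $i$-th column of $\rho_t$, and $\nabla_if$ consists of the coordinates $k\ge3$ of $\beta\alpha_i$.

The second and fourth Gibbs cumulants of $\epsilon\sigma_1$ are functions of $r=\langle\epsilon\sigma_1\rangle$. Their conditional means are
\begin{equation}
\chi=\E^\circ[1-r^2]\in[0,1],\qquad\vartheta=\E^\circ[-2(1-r^2)(1-3r^2)]\in[-2,2].
\end{equation}
By symmetry, $\sigma_2$ gives the same values. The next lemma is proved in the Appendix.

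\begin{lem}\label{lem:constants}
We have $\chi\ge e^{-\beta^2}$. If $t\to1$, then $\E\vartheta\to\vartheta_*$.
\end{lem}

We will use the dimension-free Gaussian Poincar\'e inequality in $L^p$ for Hilbert space valued maps \cite{Pisier}. It bounds the $L^p$ norm of a centered map by $C_p$ times that of its derivative, measured in Hilbert--Schmidt norm.

\begin{lem}\label{lem:derivs}
For $i=1,2$ the following hold.
\begin{enumerate}[(i)]
\item $\nabla\rho_t=o_*(S^{3/2})$, and $\nabla^k\rho_t=o_*(S^2)$ for $k=2,3,4$.
\item $\alpha_i$ and $\nabla\alpha_i$ are $O_*(S)$; $\nabla^2\alpha_i$ and $\nabla^3\alpha_i$ are $O_*(S^2)$; and $\nabla^4\alpha_i=o_*(S^2)$.
\item If $t\to1$, then
\[
\nabla_i\alpha_i=\beta\chi\,\mu^{\otimes2}+o_*(S),\qquad\nabla_i^3\alpha_i=\beta^3\vartheta\,\mu^{\otimes4}+o_*(S^2).
\]
The other blocks of $\nabla\alpha_i$ and $\nabla^3\alpha_i$ are $o_*(S)$ and $o_*(S^2)$, respectively.
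\end{enumerate}
\end{lem}

\begin{proof}
Each $\nabla_j$ adds the argument $\beta\sigma_jy$, restricted to the coordinates $k\ge3$, to a joint Gibbs cumulant. Similarly $\partial$ adds the argument $\beta N^{-1/2}\sigma_1\sigma_2$. Writing cumulants with replicas, we see that Lemma~\ref{lem:factor} applies to every derivative. The coefficient $\bar w$ is obtained by replacing each $y$ by $\epsilon$ in the cumulant.

(i) This replacement turns $yy^T$ into the constant $1$. So $\bar w=0$ for $k=1,2$. For $k=3,4$ use Lemma~\ref{lem:factor}(ii).

(ii) Lemma~\ref{lem:factor} gives the bounds on $\nabla\alpha_i$, $\nabla^3\alpha_i$ and $\nabla^4\alpha_i$. The first two coordinates of $\alpha_i$ carry a factor $N^{-1/2}=o(S)$. Their derivatives of order $k\le4$ are therefore $o_*(S^{1+k/2})$, and we may ignore them in the rest of the proof. The other coordinates are odd under $(\xi_1,\xi_2)\mapsto-(\xi_1,\xi_2)$, by the gauge flips at both sites. So are their second derivatives. The Poincar\'e inequality then bounds $\alpha_i$ by $\nabla\alpha_i$, and $\nabla^2\alpha_i$ by $\nabla^3\alpha_i$.

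(iii) The derivatives $\partial\nabla\alpha_i$ and $\partial\nabla^3\alpha_i$ are $O_*(N^{-1/2}S)$ and $O_*(N^{-1/2}S^2)$. By (ii) and the Poincar\'e inequality, we may thus replace $\nabla\alpha_i$ and $\nabla^3\alpha_i$ by their $\E^\circ$-expectations. Lemma~\ref{lem:factor}(i) gives the two displayed formulas.

Let $j$ be the site in $\{1,2\}$ other than $i$. A block with an odd number of derivatives $\nabla_j$ has zero $\E^\circ$-expectation, by the gauge flip at $j$. What remains is $\E^\circ\nabla_1^2\nabla_2^2f$, which is $O_*(S^2)$. Bessel's inequality and the symmetry of the sites give
\[
t^2\,\E|\E^\circ\nabla_1^2\nabla_2^2f|^2\le\E|\nabla_1\nabla_2f|^2\le\frac{C\,\E|K_t|^2}{N^2}\le N^{o(1)}\frac{S^4}{\omega^2}.
\]
So this block is $\ll S^2$.
\end{proof}

\subsection{The rotation identity}

\begin{prop}\label{prop:cavity}
We have $\Theta=O(S^6+S^2/N)$. If $t'\to1$, then $\Theta\le-cS^6+CS^2/N$.
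\end{prop}

\begin{proof}
\emph{Step 1: reduction to two sites.} The commutator in \eqref{eq:Theta} is antisymmetric. Since $\rho^A_{11}=\rho^A_{22}=1/N$, its $(1,2)$ entry is
\[
\sum_{k\ge3}(\rho^A_{1k}J^A_{2k}-\rho^A_{2k}J^A_{1k})+\rho^A_{12}(J^A_{22}-J^A_{11}).
\]
The last term does not contribute to $\Theta$, because the diagonal of $J^A$ is centered and independent of $(\rho^A,\rho^B)$. By the symmetry of the sites,
\begin{equation}\label{eq:UW}
\Theta=\frac{N-1}N\,\E[UW],\qquad U=\xi_2^A\cdot\alpha_1^A-\xi_1^A\cdot\alpha_2^A,\qquad W=\alpha_2^A\cdot\rho^B\alpha_1^B .
\end{equation}
Note that $U=\beta^{-1}\caD f^A$, where $\caD=\xi_2\cdot\nabla_1-\xi_1\cdot\nabla_2$ generates the rotations that mix $\xi_1$ and $\xi_2$.

Let $\bar f$ and $\bar U=\beta^{-1}\caD\bar f$ be the averages of $f^A$ and $U$ over $J^A_{12}$. On branch $A$,
\[
|\partial U|\le CN^{-1/2}\,\E\big[|\xi_1\cdot y|+|\xi_2\cdot y|\mid\caF_t\big].
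\]
By the symmetry of the sites, $\E(\xi_i\cdot y)^2\le2N^{-1}\E\|J\|_\op^2+C/N\le C$. On either branch, $\partial W=O_*(N^{-1/2}S^2)$, by Lemma~\ref{lem:factor} applied to the three factors of $W$ with $\ell=1,2,1$. The Poincar\'e inequality in $(J_{12}^A,J_{12}^B)$ gives
\begin{equation}\label{eq:bar}
\E[UW]=\E[\bar UW]+O(S^2/N).
\end{equation}

\emph{Step 2: the low degrees vanish.} Let $\bar f=\sum_kf_k$ be the Hermite expansion in $(\xi_1^A,\xi_2^A)$, with the other variables fixed. The operator $\caD$ preserves the space of degree $k$ and has norm at most $k$ on it. By the gauge flips and the exchange of the two sites, $\bar f$ is even in $\xi_1$, even in $\xi_2$, and symmetric in the pair. Hence $f_1=f_3=0$, and $f_2=q(\xi_1)+q(\xi_2)+\text{const}$ for a single quadratic form $q$. Such a function is annihilated by $\caD$. Therefore
\[
\bar U=U_4+U_>,\qquad U_4=\beta^{-1}\caD f_4,\qquad U_>=\beta^{-1}\sum_{k\ge5}\caD f_k .
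\]
By Lemma~\ref{lem:derivs}(ii),
\begin{equation}\label{eq:Unorms}
\|U_4\|_2\le C\|\nabla^4f\|_2=O(S^2),\qquad\|U_>\|_2\le C\|\nabla^5f\|_2=o(S^2).
\end{equation}

\emph{Step 3: the fourth derivative of $W$.} Let $\nabla^4W$ be the fourth derivative in all four vectors $\xi_1^A,\xi_2^A,\xi_1^B,\xi_2^B$. In the Leibniz expansion, let $k,l,n$ be the numbers of derivatives that fall on $\alpha_2^A,\rho^B,\alpha_1^B$. Lemma~\ref{lem:derivs} gives the following sizes.
\[
\begin{array}{c|c|c|c|c}
l\ge2&l=1&(4,0,0),\ (0,0,4)&(2,0,2)&(3,0,1),\ (1,0,3)\\ \hline
o_*(S^4)&o_*(S^{9/2})&o_*(S^4)&O_*(S^5)&O_*(S^4)
\end{array}
\]
So $\nabla^4W=O_*(S^4)$. By the iterated Poincar\'e inequality, $W$ is within $O(S^4)$ in $L^2$ of a polynomial of degree at most three in the four vectors, with coefficients depending on the other variables. Such a polynomial is orthogonal to every Hermite component of degree at least four in $(\xi_1^A,\xi_2^A)$. Thus
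\begin{equation}\label{eq:pair}
|\E[U'W]|\le CS^4\|U'\|_2
\end{equation}
for every sum $U'$ of such components. The first assertion follows from \eqref{eq:UW}--\eqref{eq:pair}. We also get $\E[U_>W]=o(S^6)$.

\emph{Step 4: the sign.} Suppose that $t'\to1$, and so $t\to1$. Put $Y_i=\mu^A\cdot\xi_i^A$, and denote Wick powers by colons. Lemma~\ref{lem:derivs}(iii) determines the coefficient tensor $\E^\circ\nabla^4f$ of $f_4$. Up to errors of degree four and of $L^2$ norm $o(S^2)$,
\[
f_4=\frac{\beta^4\vartheta^A}{24}\big(\wick{Y_1^4}+\wick{Y_2^4}\big),\qquad U_4=\frac{\beta^3\vartheta^A}6\big(\wick{Y_1^3}\,Y_2-\wick{Y_2^3}\,Y_1\big).
\]
By \eqref{eq:pair} and Gaussian integration by parts,
\[
\E[U_4W]=\frac{\beta^3}6\,\E\big[\vartheta^A(d_1^3d_2W-d_2^3d_1W)\big]+o(S^6),\qquad d_i=\mu^A\cdot(t\nabla_i^A+t'\nabla_i^B).
\]
Only the last column of the table contributes at order $S^6$. By Lemma~\ref{lem:derivs}(iii), every $d_2$ must then fall on $\alpha_2^A$ and every $d_1$ on $\alpha_1^B$. Up to errors $o_*(S^6)$, Lemma~\ref{lem:rankone} and \eqref{eq:cross} give
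\begin{align*}
d_2^3d_1W&=\beta^4\vartheta^A\chi^B\,|\mu^A|^6|\mu^B|^2(\mu^A\cdot\mu^B)^2=\beta^4\vartheta^A\chi^B\,\eta^2S^6,\\
d_1^3d_2W&=\beta^4\chi^A\vartheta^B\,|\mu^A|^2|\mu^B|^2(\mu^A\cdot\mu^B)^4=\beta^4\chi^A\vartheta^B\,\eta^4S^6 .
\end{align*}
We have $|\vartheta^A\chi^A\vartheta^B|\le4$. By Lemma~\ref{lem:constants}, $\E[(\vartheta^A)^2\chi^B]\ge e^{-\beta^2}\vartheta_*^2-o(1)$. Hence
\[
\E[U_4W]\le\frac{\beta^7}6\,\eta^2S^6\big(4\eta^2-e^{-\beta^2}\vartheta_*^2+o(1)\big)\le-cS^6,
\]
by the choice \eqref{eq:eta} of $\eta$.
\end{proof}

The two evaluations of $\Theta$ are incompatible, as we now check.

\begin{proof}[Proof of Theorem~\ref{thm:general}]
By \eqref{eq:sS}, $S^2/N=N^{-1/3+o(1)}sS^4$. Also $S/\omega\le N^{o(1)}(s+S^2)$. This is clear if $S\ge1/\omega$. If $S<1/\omega$, then \eqref{eq:sS} gives $s\ge N^{-o(1)}\omega^{-2}\ge N^{-o(1)}S/\omega$. So Proposition~\ref{prop:ibp} and Lemma~\ref{lem:times} give, for any constant $C$,
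\begin{equation}\label{eq:final}
\Theta-CS^2/N\ge N^{-o(1)}sS^4-N^{-c}S^6 .
\end{equation}
After passing to a subsequence, one of two cases holds.

If $s>N^{-1/4}$, then $S^2\le N^{-1/6+o(1)}s$ by \eqref{eq:sS}. The right side of \eqref{eq:final} is then at least $N^{1/6-o(1)}S^6$. This contradicts the first assertion of Proposition~\ref{prop:cavity}.

If $s\le N^{-1/4}$, then $t'\to1$ by Lemma~\ref{lem:times}. The right side of \eqref{eq:final} is at least $-o(S^6)$. This contradicts the second assertion of Proposition~\ref{prop:cavity}.

Hence \eqref{eq:contra} holds along no subsequence, for any $c>0$.
\end{proof}

\appendix
\section{Appendix: the cavity constants}

We prove Lemma~\ref{lem:constants}. We use Lemma~\ref{lem:derivs}, whose proof does not depend on it.

\subsection{Lower bound on $\chi$}

Here $J=\sqrt2\,g_1$. Let $\langle\cdot\rangle_-$ be the Gibbs average over $(\sigma_2,\dots,\sigma_N)$ with site $1$ deleted, and let $z=N^{-1/2}\sum_{k\ge2}J_{1k}\sigma_k$. The first row of $J$ is independent of $\langle\cdot\rangle_-$, $g^\circ$ and the function $\epsilon$, jointly. The cumulants of $\epsilon\sigma_1$ are the derivatives at $h=0$ of $\log\langle\cosh(h+\beta\epsilon z)\rangle_-$. In particular,
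\[
1-r^2=\frac{\langle e^{\beta\epsilon z}\rangle_-\langle e^{-\beta\epsilon z}\rangle_-}{\langle\cosh\beta z\rangle_-^2}\ge\langle\cosh\beta z\rangle_-^{-2}.
\]
Since $\E^\circ\langle\cosh\beta z\rangle_-\le e^{\beta^2/2}$, Jensen's inequality gives $\chi\ge e^{-\beta^2}$.

\subsection{The signs $\epsilon$ make the overlaps nonnegative}

Assume now that $t\to1$. We claim that
\begin{equation}\label{eq:positive}
\E\big\langle|R_{12}|-x^1\cdot x^2\big\rangle\to0 .
\end{equation}
By the symmetry of the sites, Bessel's inequality and Lemma~\ref{lem:derivs}(iii),
\[
S^2=\E|\alpha_1|^2\ge t\,\E|\E^\circ\nabla_1\alpha_1|^2=(\beta^2\E\chi^2+o(1))S^2 .
\]
So $\E\chi\le1/\beta+o(1)$. Equivalently, $\E\langle\epsilon^1\epsilon^2\sigma_1^1\sigma_1^2\rangle\ge1-1/\beta-o(1)$.

To average this over the sites, we express $\epsilon^1\epsilon^2$ symmetrically. Let $E=\rho_t-\mu\mu^T$ and $E_+=(E^2)^{1/2}$. Then $2|y^1\cdot Ey^2|\le y^1\cdot E_+y^1+y^2\cdot E_+y^2$, so
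\[
\E\langle|y^1\cdot Ey^2|\rangle\le\E\Tr(E_+\rho_t)\le\E[|E||\rho_t|]=o(S^2).
\]
By Lemma~\ref{lem:factor}, $(\mu\cdot y^1)(\mu\cdot y^2)/S^2-\epsilon^1\epsilon^2\to0$ in probability. Hence $\epsilon^1\epsilon^2=\sgn(y^1\cdot\rho_ty^2)$ with probability tending to one. The right side is invariant under permutations of the sites. Therefore
\[
\E\langle x^1\cdot x^2\rangle=\E\langle\epsilon^1\epsilon^2\sigma_1^1\sigma_1^2\rangle+o(1)\ge1-1/\beta-o(1)=\E\langle|R_{12}|\rangle-o(1),
\]
by Conditions~\ref{cond:array} and~\ref{cond:parisi}. Since $x^1\cdot x^2\le|R_{12}|$, this proves \eqref{eq:positive}.

\subsection{The limit of $\E\vartheta$}

We first pass to the measure $\E\langle\cdot\rangle_-$. Dropping the first coordinate changes overlaps by $O(1/N)$. The marginal of the Gibbs measure on $(\sigma_2,\dots,\sigma_N)$ has density at least $1/\langle\cosh\beta z\rangle_-$ with respect to $\langle\cdot\rangle_-$, and this denominator has bounded mean. So \eqref{eq:positive} also holds under $\E\langle\cdot\rangle_-$.

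Condition~\ref{cond:array} transfers as well. The measure $\langle\cdot\rangle_-$ is the Gibbs measure of the $(N-1)$-spin model at inverse temperature $\beta$, reweighted by $e^{-\beta\delta_NH_{N-1}}$ with $0\le\delta_N\le1/N$. In that model $\max|H_{N-1}|\le2N$ with probability tending to one. Moreover $H_{N-1}(\sigma)$ has variance at most $N/2$ under $\E\langle\cdot\rangle$, by the following argument from \cite{AL1}. Given $\sigma$, the law of the couplings has a log-concave density with respect to the standard Gaussian measure, so the Brascamp--Lieb inequality \cite{BrL} bounds the conditional variance by $N/2$. By gauge invariance, the conditional mean does not depend on $\sigma$. It follows that the reweighting changes the measure by $o(1)$ in expected total variation.

Thus, under $\E\langle\cdot\rangle_-$, the array $(x^a\cdot x^{a'})_{a<a'}$ converges to the overlap array of the Ruelle cascade. Given the deleted-site system and $g^\circ$, the field $\epsilon z$ is centered Gaussian with covariance $x^1\cdot x^2+O(1/N)$. Consider
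\[
\Phi_N(h)=\E\log\langle\cosh(h+\beta\epsilon z)\rangle_- .
\]
Truncation and polynomial approximation of the logarithm show that this is a continuous functional of the law of the covariance array. For the Ruelle cascade with overlap law $\zeta$ and unit diagonal, its value is $\Phi(0,h)$. Both facts are standard; see \cite[Chapters~1--3]{Panchenko}. So $\Phi_N(h)\to\Phi(0,h)$ for every $h$.

The fifth derivative of $\Phi_N$ is an averaged cumulant of a $\pm1$ variable, so it is bounded uniformly in $N$ and $h$. Hence the fourth derivatives converge, and
\[
\E\vartheta=\Phi_N^{(4)}(0)\longrightarrow\partial_h^4\Phi(0,0)=\vartheta_* .
\]
This completes the proof of Lemma~\ref{lem:constants}.\qed

\end{document}
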